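\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\HL}{\mathrm{HL}}
\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\,\mathrm d}

\title{Prime tuples and primes between consecutive squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The moments of primes in short intervals are usually studied under the Hardy--Littlewood prime tuples conjecture with a square-root error term. We show that this hypothesis implies the prime number theorem in \emph{every} interval $(x,x+x^\theta]$ with $\theta>5/11$. It therefore implies Legendre's conjecture for all large squares, which is not known to follow from the Riemann hypothesis. For this last conclusion an error term $O(X^{0.618})$ is enough, and so is the expected bound for the fourth moment in intervals of length at most $X^{1/4}$. If the hypothesis holds for longer shifts, we also obtain the prime number theorem in every reduced class to every modulus $q\le x^{32/63-\eps}$, and hence a Linnik exponent smaller than $2$.
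\end{abstract}

\section{Introduction}

For a set $\mathcal D=\{d_1,\dots,d_k\}$ of distinct positive integers, write
\[
\sum_{n\le X}\prod_{j=1}^k\Lambda(n+d_j)=\mathfrak S(\mathcal D)X+E_k(X;\mathcal D),
\qquad
\mathfrak S(\mathcal D):=\prod_p\Big(1-\frac1p\Big)^{-k}\Big(1-\frac{\nu_p(\mathcal D)}p\Big),
\]
where $\nu_p(\mathcal D)$ counts the classes modulo $p$ that $\mathcal D$ meets. Hardy and Littlewood \cite{HL} conjectured that $E_k(X;\mathcal D)=o(X)$, and one expects square-root cancellation. For $\frac12\le\sigma<1$ and $0<\kappa<1$, we denote by $\HL(\sigma,\kappa)$ the hypothesis that, for every $k\ge1$ and $\eps>0$,
\begin{equation}\label{hyp}
E_k(X;\mathcal D)\ll_{k,\eps}X^{\sigma+\eps}\qquad\big(X\ge2,\ \mathcal D\subset[1,X^\kappa]\big).
\end{equation}

Montgomery and Soundararajan \cite{MS} used \eqref{hyp} with $\sigma=\frac12$ to evaluate the moments
\[
M_k(X,H):=\frac1X\sum_{n\le X}\big(\psi(n+H)-\psi(n)-H\big)^k,\qquad \psi(x):=\sum_{n\le x}\Lambda(n),
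\]
for even $k$, when $H/\log X\to\infty$ and $H\le X^{1/k-\eps}$. For odd $k$, the relevant sums of singular series were bounded by Kuperberg \cite{K} and by Bloom and Kuperberg \cite{BK}. De la Bret\`eche \cite{dlB} found their asymptotic value for $k=3$ and deduced a conditional formula for $M_3(X,H)$ in the range $H\le X^{1/3}$.

These results describe a typical interval. We ask what the same hypothesis says about every interval. Guth and Maynard \cite{GM} proved that $\psi(x+h)-\psi(x)\sim h$ for $h\ge x^{17/30+\eps}$, and the Riemann hypothesis gives $h\ge x^{1/2+\eps}$. On that hypothesis, Cram\'er's bound $p_{n+1}-p_n\ll\sqrt{p_n}\log p_n$ has been improved only in the constant \cite{CMS}. Adding Montgomery's pair correlation conjecture gives $o(\sqrt{p_n\log p_n})$ \cite{HBG}. Neither bound reaches Legendre's conjecture that a prime lies between $n^2$ and $(n+1)^2$.

At first sight \eqref{hyp} cannot help. Replace $\Lambda$ by $0$ on all the intervals $(2^j,2^j+j2^{j/2}]$. Each correlation sum changes by $O(X^{1/2+\eps})$, so \eqref{hyp} is unaffected, while the new function has gaps much longer than $\sqrt x$. Our main result shows that the multiplicative structure of the integers rules out such behaviour for the primes themselves.

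\begin{theorem}\label{main}
Assume $\HL(\frac12,\frac13)$. For every $\theta>5/11$ there is a $\delta>0$ such that
\begin{equation}\label{pnt}
\psi(x+h)-\psi(x)=h+O(hx^{-\delta})\qquad(x\ge2,\ x^\theta\le h\le x).
\end{equation}
More generally, if $\frac12\le\sigma<\frac{\sqrt5-1}2=0.61803\ldots$ and $\HL(\sigma,\frac\sigma{1+\sigma})$ holds, then the same conclusion holds for every
\[
\theta>\theta_\sigma:=\frac{\sigma(2+\sigma)}{1+3\sigma+\sigma^2}.
\]
\end{theorem}

We have $\theta_{1/2}=5/11$, and the condition on $\sigma$ says exactly that $\theta_\sigma<\frac12$. The case $k=1$ of \eqref{hyp} is equivalent to the absence of zeros of $\zeta(s)$ with $\Re s>\sigma$. For $\sigma>\frac12$ we therefore pass the square-root barrier without assuming the Riemann hypothesis.

\begin{corollary}\label{cor}
Under the hypothesis of Theorem \ref{main}, we have $p_{n+1}-p_n\ll p_n^{\theta_\sigma+\eps}$ and
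\[
\pi\big((n+1)^2\big)-\pi(n^2)\sim\frac n{\log n}\qquad(n\to\infty).
\]
In particular $\sqrt{p_{n+1}}-\sqrt{p_n}\to0$, and the conjectures of Legendre, Oppermann and Andrica hold with at most finitely many exceptions.
\end{corollary}

The proof uses moments of arbitrarily large order. At some cost in the exponent, the fourth moment alone is sufficient.

\begin{theorem}\label{fourth}
Suppose that, for every $\eps>0$,
\begin{equation}\label{hyp4}
M_4(X,H)\ll_\eps H^2X^\eps\qquad(X\ge2,\ H\in\mathbb N,\ H\le X^{1/4}).
\end{equation}
Then for every $\theta>26/53$ there is a $\delta>0$ for which \eqref{pnt} holds.
\end{theorem}

The bound \eqref{hyp4} follows from the cases $k\le4$ of $\HL(\frac12,\frac14)$; see \cite{MS} or Lemma \ref{moments} below. It too is unaffected by the modification of $\Lambda$ described above.

Arithmetic progressions present the same barrier. The generalized Riemann hypothesis gives the asymptotic formula for $\psi(x;q,a)$ when $q\le x^{1/2-\eps}$, and it bounds the least prime in a reduced class by $(\phi(q)\log q)^2$ for $q>3$ \cite{LLS}.

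\begin{theorem}\label{prog}
Assume $\HL(\frac12,\kappa)$ for every $\kappa<1$. For every $\vartheta<32/63$ there is a $\delta>0$ such that
\[
\psi(x;q,a)=\frac x{\phi(q)}\big(1+O(x^{-\delta})\big)\qquad\big(q\le x^\vartheta,\ (a,q)=1\big).
\]
Consequently every reduced class modulo $q$ contains a prime $p\ll_\eps q^{63/32+\eps}$.
\end{theorem}

All three theorems are conditional, and we prove no case of \eqref{hyp}. We compare them with the consequences of the generalized Riemann hypothesis, so the comparison is unaffected by the recently reported proof of that hypothesis (mentioned in \cite{Pi}), which we have not examined and do not use.

The closest earlier results that we know are of two kinds. First, Legendre's conjecture follows for large $n$ from a strong form of the pair correlation conjecture, or from a regularity hypothesis on the Selberg integral; see Bazzanella \cite{Ba1,Ba2} and the references there. Hypotheses on the pair correlation of zeros likewise lower the bound for the least prime \cite{KLM}. Such assumptions bear directly on the scale of the conclusion, whereas ours cannot see the deletion of $\sqrt x$ primes. Second, Friedlander and Iwaniec \cite{FI1,FI2} crossed both barriers in suitable ranges by assuming the existence of exceptional characters, which the generalized Riemann hypothesis excludes.

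\medskip
We now describe the method, taking $\sigma=\frac12$ and ignoring factors $x^\eps$. For positive integers $n,r,L$, put
\begin{equation}\label{defDelta}
\Delta(n;r,L):=\frac1L\sum_{j=1}^L\Lambda(n+jr)-\frac r{\phi(r)}\mathbf 1_{(n,r)=1},
\qquad
\cM_k(X;r,L):=\sum_{n\le X}\Delta(n;r,L)^k.
\end{equation}
If $L$ is a small power of $X$, high moments show that $\Delta(n;r,L)$ is small for all but about $X^{1/2}$ integers $n\le X$ (Lemma \ref{moments}). An irregular interval $(x,x+h]$ with $h<\sqrt x$ supplies too few exceptions to contradict this. We therefore move the irregularity to smaller integers, where fewer exceptions are allowed, while keeping its total size $h$.

The tool is Vaughan's identity \cite{Va}. With $\mu_U:=\mu\mathbf 1_{[1,U]}$ and $c:=\mu_U*1$, it reads
\begin{equation}\label{vaughan}
\Lambda_{>V}=\mu_U*\log-\mu_U*1*\Lambda_{\le V}-c_{>U}*\Lambda_{>V},
\end{equation}
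where a subscript restricts the argument. We keep the factors $\Lambda$ on the right as primes, and never treat them as arbitrary coefficients.

The last term involves the primes in the intervals $(x/m,(x+h)/m]$. For $m\asymp M$, these intervals contain about $h$ distinct integers, all of size $x/M$. Most of the intervals are therefore regular, provided that $(x/M)^{1/2}<h$ and $M<h$. This is the first counting method (Section \ref{sec1}), and it leads to the choice $U=x/h^2$, $V=x/h$.

The middle term of \eqref{vaughan} then has level $UV$, which is much larger than $h$. For fixed $u$, the integers $d\asymp D$ such that $ud$ has a multiple in $(x,x+h]$ have density about $1/K$, where $K=uD/h$. We cut this sparse set into short progressions with differences $r$ of size about $K$. As $u$ varies we obtain about $h$ pairs $(n,r)$, while the moments allow only $KD^{1/2}$ exceptional pairs. This is the second counting method (Section \ref{sec2}). It requires $UV^{3/2}<h^2$, that is, $h>x^{5/11}$.

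The plan is modelled on Burgess's method \cite{Bu}, in which square-root bounds for correlations of a character, combined with multiplicativity, control sums shorter than the square root of the modulus. Passing from almost all intervals to all intervals through a cofactor is a familiar device; see for instance \cite{MR}. Sums like our middle term occur in Ramachandra's work \cite{Ra} on large prime factors. Cutting a neighbourhood of a hyperbola into progressions is an idea that goes back to Voronoi's dissection and is also used in \cite{MSTT}.

Section \ref{seclem} collects the auxiliary results, including the three published estimates that we quote. Theorems \ref{fourth} and \ref{prog} are proved in the last two sections. Throughout, $\e(t):=\e^{2\pi it}$, $\tau$ is the divisor function, and $\|t\|$ is the distance from $t$ to $\mathbb Z$. The number $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\eps$, $k$ and the fixed exponents.

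\section{Technical lemmas}\label{seclem}

\subsection{Moments along short progressions}

We need only upper bounds for even moments. The following inequality disposes of repeated shifts.

\begin{lemma}\label{newton}
Let $k\ge2$ be even, and let $f_1,\dots,f_L$ be real numbers with $|f_j|\le F$. Put $S:=\sum_jf_j$, and let $P$ be the sum of $f_{j_1}\cdots f_{j_k}$ over ordered $k$-tuples of distinct indices. Then
\[
|P-S^k|\le\tfrac12S^k+O_k(F^kL^{k/2}).
\]
\end{lemma}

\begin{proof}
Write $S_\nu:=\sum_jf_j^\nu$. By Newton's identities, $P-S^k$ is a linear combination, with coefficients depending only on $k$, of products $S^iS_{\nu_1}\cdots S_{\nu_t}$ in which $i\le k-2$, every $\nu_l\ge2$, and $i+\sum_l\nu_l=k$. For $\nu\ge2$ we have $|S_\nu|\le(F\sqrt L)^\nu$. Each product is thus at most $|S|^i(F\sqrt L)^{k-i}$ in absolute value, and Young's inequality gives the result.
\end{proof}

For finite sets $I,J$ of integers, let $\mathfrak S^{(r)}(I)$ be the product defining $\mathfrak S(I)$ with the primes dividing $r$ omitted, so that $\mathfrak S^{(r)}(\varnothing)=1$, and put
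\[
\mathfrak S_0^{(r)}(J):=\sum_{I\subset J}(-1)^{|J|-|I|}\mathfrak S^{(r)}(I).
\]

\begin{lemma}\label{sing}
For even $k\ge2$ we have, uniformly for $r,L\ge1$,
\[
\sum_{\substack{1\le j_1,\dots,j_k\le L\\ j_i\ \mathrm{distinct}}}\mathfrak S_0^{(r)}(\{j_1,\dots,j_k\})\ll L^{k/2}(\log2L)^k.
\]
\end{lemma}

\begin{proof}
The theorem of Montgomery and Vaughan \cite{MV} states that, for all $q,L\ge1$,
\begin{equation}\label{mv}
\frac1q\sum_{n\bmod q}\Big(\sum_{j=1}^L\mathbf 1_{(n+j,q)=1}-L\frac{\phi(q)}q\Big)^k
\ll_k\Big(L\frac{\phi(q)}q\Big)^{k/2}+L\frac{\phi(q)}q.
\end{equation}
Let $q$ be the product of the primes $p\le(2L)^k$ that do not divide $r$, and put $g(n):=\mathbf 1_{(n,q)=1}\,q/\phi(q)$. Then $g(n)\ll\log2L$. Let $I\subset[1,L]$ have at most $k$ elements. By the Chinese remainder theorem, the mean of $\prod_{j\in I}g(n+j)$ modulo $q$ is the part of $\mathfrak S^{(r)}(I)$ coming from $p\le(2L)^k$. The other factors are $1+O(p^{-2})$, so their product is $1+O(L^{-k})$. Hence, for $J\subset[1,L]$ with $|J|=k$,
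\[
\mathfrak S_0^{(r)}(J)=\frac1q\sum_{n\bmod q}\prod_{j\in J}\big(g(n+j)-1\big)+O\big(L^{-k}(\log2L)^k\big).
\]
We sum over the tuples, apply Lemma \ref{newton} with $f_j=g(n+j)-1$, and use \eqref{mv}.
\end{proof}

\begin{lemma}\label{moments}
Let $k\ge2$ be even, and suppose that \eqref{hyp} holds for sets of at most $k$ elements. Then, uniformly for $X\ge2$ and $rL\le X^\kappa$,
\[
\cM_k(X;r,L)\ll X^\eps\big(XL^{-k/2}+X^\sigma\big).
\]
\end{lemma}

\begin{proof}
If $(n,r)>1$ and $\Lambda(n+jr)\ne0$, then $n+jr$ is a power of a prime dividing $r$. There are $O((\log X)^2)$ such integers up to $2X$. By convexity, the $n$ with $(n,r)>1$ contribute $O(X^\eps)$ to $\cM_k$. They also contribute $O(X^\eps)$ to any correlation sum whose shifts are multiples of $r$.

Put $\rho:=r/\phi(r)\ll X^\eps$. For non-empty $I$ we have $\mathfrak S(\{jr:j\in I\})=\rho^{|I|-1}\mathfrak S^{(r)}(I)$. Thus, for $I\subset[1,L]$ with $1\le|I|\le k$,
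\[
\sum_{\substack{n\le X\\(n,r)=1}}\prod_{j\in I}\Lambda(n+jr)=\rho^{|I|-1}\mathfrak S^{(r)}(I)X+O(X^{\sigma+\eps}).
\]
This also holds for $I=\varnothing$, by M\"obius inversion. For $|J|=k$ it follows that
\[
\sum_{\substack{n\le X\\(n,r)=1}}\prod_{j\in J}\big(\Lambda(n+jr)-\rho\big)=\rho^{k-1}\mathfrak S_0^{(r)}(J)X+O(X^{\sigma+\eps}).
\]
Apply Lemma \ref{newton} with $f_j=\Lambda(n+jr)-\rho$, in the form $S^k\le2P+O(X^\eps L^{k/2})$. Summing over the $n$ coprime to $r$ and using Lemma \ref{sing}, we obtain
\[
L^k\cM_k(X;r,L)\ll X^\eps\big(XL^{k/2}+L^kX^\sigma\big).\qedhere
\]
\end{proof}

\subsection{Rational approximation of the slope of a hyperbola}

\begin{lemma}\label{slope}
Let $Q\ge2$ and $y,D>0$ satisfy $yQ>4D^2$. For $z\in[D,2D]$, let $r(z)$ be the least positive integer $r$ with $\|ry/z^2\|\le1/Q$, and let $a(z)$ be an integer nearest to $r(z)y/z^2$. Then $r(z)\le Q$, $(a(z),r(z))=1$, and
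\[
\int_D^{2D}\frac{\mathrm dz}{r(z)}\ll\frac{D\log Q}Q.
\]
\end{lemma}

\begin{proof}
Dirichlet's theorem gives $r(z)\le Q$, and minimality gives coprimality. Fix $r$ and put $Y:=ry/D^2$. On $[D,2D]$ the function $ry/z^2$ decreases, takes its values in $(1/Q,Y]$, and has derivative $\gg Y/D$ in absolute value. It comes within $1/Q$ of an integer $a$ only if $1\le a\le2Y$. For each such $a$, this happens on a set of measure $O(D/(YQ))$. Hence $r(z)=r$ on a set of measure $O(D/Q)$, and it remains to sum over $r\le Q$.
\end{proof}

\subsection{Oscillating sums over primes}

Put $s(t):=t-\lfloor t\rfloor-\frac12$. The next two lemmas are unconditional and are not needed for Theorem \ref{main}. The first is due to Liu, Wu and Yang \cite[Proposition 4.1]{LWY}.

\begin{lemma}\label{lwy}
For $y\ge3$ and $y^{6/13}\le D\le y^{2/3}$,
\[
\sum_{D<d\le2D}\Lambda(d)\,s(y/d)\ll y^{1/6+\eps}D^{7/12}.
\]
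\end{lemma}

\begin{lemma}\label{kloost}
For $q\ge2$, $(a,q)=1$ and $1\le y\le q^{4/3}$,
\[
\sum_{\substack{d\le y\\(d,q)=1}}\Lambda(d)\,\e\Big(\frac{a\overline d}q\Big)\ll q^\eps\big(y^{15/16}+q^{1/4}y^{2/3}\big),
\]
where $\overline d$ is the inverse of $d$ modulo $q$.
\end{lemma}

\begin{proof}
Fouvry and Shparlinski \cite{FS}, extending a theorem of Garaev for prime moduli, prove this bound for the sum of $\e(a\overline p/q)$ over the primes $p\nmid q$ in $[y,2y)$, when $q^{3/4}\le y\le q^{4/3}$ (see also \cite[Section 1]{Ir}). For $y<q^{3/4}$ that bound is trivial. We add dyadic ranges and sum by parts. Higher prime powers contribute $O(y^{1/2})$.
\end{proof}

\section{First counting method}\label{sec1}

\subsection{Preliminaries}

In Theorems \ref{main} and \ref{fourth} we may decrease $\theta$, and so suppose that $\theta<\frac12$. By cutting $(x,x+h]$ into equal pieces, we may also suppose that
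\begin{equation}\label{size}
\tfrac12x^\theta\le h\le2x^\theta,
\end{equation}
with $x$ large. Let $U,V$ be parameters with
\begin{equation}\label{UV}
U\ge1,\qquad h\le\sqrt x\le V,\qquad UV\le x.
\end{equation}
The function $c=\mu_U*1$ satisfies $c(1)=1$, $c(m)=0$ for $1<m\le U$, and $|c|\le\tau$. The identity \eqref{vaughan} follows from this and from $c*\Lambda=\mu_U*\log$.

Let $W(n):=\lfloor(x+h)/n\rfloor-\lfloor x/n\rfloor$ be the number of multiples of $n$ in $(x,x+h]$. We set
\begin{align*}
\Sigma_1&:=\sum_{U<m\le x/V}\Big|\psi\Big(\frac{x+h}m\Big)-\psi\Big(\frac xm\Big)-\frac hm\Big|,\\
\Sigma_2&:=\sum_{u\le U}\Big|\sum_{d\le V}\Lambda(d)\Big(W(ud)-\frac h{ud}\Big)\Big|.
\end{align*}

\begin{lemma}\label{decomp}
If $\psi(t)=t+O(t^{9/10})$ and \eqref{UV} holds, then
\[
\psi(x+h)-\psi(x)-h\ll x^\eps\Big(\Sigma_1+\Sigma_2+U+\frac{hUV}x+hV^{-1/10}\Big).
\]
\end{lemma}

\begin{proof}
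Summing \eqref{vaughan} over $(x,x+h]$ gives $\psi(x+h)-\psi(x)=T_1-T_2-T_3$, say. Since $h^2\le x$,
\[
T_1=h\sum_{u\le U}\frac{\mu(u)}u\log\frac xu+O(U\log x).
\]
The assumption on $\psi$ gives $\sum_{d\le V}\Lambda(d)/d=\log V-\gamma+O(V^{-1/10})$, where $\gamma$ is Euler's constant. Hence
\[
T_2=h\sum_{u\le U}\frac{\mu(u)}u(\log V-\gamma)+O\big(\Sigma_2+hV^{-1/10}\log x\big).
\]
In $T_3$, let $m$ be the argument of $c$ and $d$ that of $\Lambda$. The condition $d>V$ is automatic when $m\le x/V$. At most one larger $m$ occurs, because $h\le V$, and it contributes $O(x^\eps(1+hV/x))$. Thus
\[
T_3=h\sum_{U<m\le x/V}\frac{c(m)}m+O\Big(x^\eps\Big(\Sigma_1+1+\frac{hV}x\Big)\Big).
\]
Finally,
\[
1+\sum_{U<m\le x/V}\frac{c(m)}m=\sum_{m\le x/V}\frac{c(m)}m
=\sum_{u\le U}\frac{\mu(u)}u\Big(\log\frac x{uV}+\gamma\Big)+O\Big(\frac{UV}x\Big).
\]
The three sums over $u$ cancel in $T_1-T_2-T_3$, leaving the main term $h$.
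\end{proof}

\subsection{The case of a large prime variable: $d>V$}

For $U\le M\le x/V$, let $\Sigma_1(M)$ be the part of $\Sigma_1$ with $M<m\le2M$.

\begin{lemma}\label{large}
Assume \eqref{UV}. If $k\ge2$ is even and $L$ is an integer with $1\le L\le h/M$, then
\[
\Sigma_1(M)\ll h^{1-1/k}\cM_k(2x/M;1,L)^{1/k}+ML\log x.
\]
\end{lemma}

\begin{proof}
Translating an interval by at most $L$ changes the sum of $\Lambda$ over it by $O(L\log x)$. Therefore
\[
\psi\Big(\frac{x+h}m\Big)-\psi\Big(\frac xm\Big)-\frac hm=\sum_{x/m<n\le(x+h)/m}\Delta(n;1,L)+O(L\log x).
\]
Every $n$ that occurs exceeds $V\ge h$. It has at most one multiple in $(x,x+h]$, and so occurs for only one $m$. These integers $n$ are at most $2x/M$, and their number is $\ll M(h/M+1)\ll h$. H\"older's inequality completes the proof.
\end{proof}

\section{Second counting method}\label{sec2}

\subsection{Choice of parameters and reduction of the range}

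In this section we assume $\HL(\sigma,\kappa)$ with $\kappa=\sigma/(1+\sigma)$, and $\theta_\sigma<\theta<\frac12$. Note that $\frac13\le\kappa<\frac12$. The case $k=1$ of \eqref{hyp} gives
\begin{equation}\label{quasi}
\psi(t)=t+O(t^{\sigma+\eps}).
\end{equation}
Fix a small $\eta\in(0,\frac1{20}]$ and an even integer $k\ge2/\eta$, and put
\begin{equation}\label{par}
Z:=x^\eta,\qquad U:=x(Z/h)^{1/\sigma},\qquad V:=xZ^2/h.
\end{equation}
Each of the two inequalities
\[
1-\frac\theta\sigma+(1+\sigma)(1-\theta)<2\theta,\qquad
1-\frac\theta\sigma+(1-\kappa)(1-\theta)<\theta
\]
is equivalent to $\theta>\theta_\sigma$. By \eqref{size}, we can therefore choose $\eta$ so that, for large $x$,
\begin{equation}\label{C1}
Z^6UV^{1+\sigma}\le h^2,\qquad Z^4UV^{1-\kappa}\le h.
\end{equation}
As $V\ge h$ and $\sigma\ge\frac12$, the first of these implies
\begin{equation}\label{C2}
Z^6UV^\sigma\le h,\qquad Z^{12}U^2V\le h^2,\qquad UV\le x/Z^4.
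\end{equation}
Also $U\ge x/h^2\ge1$, so \eqref{UV} holds.

We split $\Sigma_2$ into $O((\log x)^2)$ sums
\[
\Sigma_2(A,D):=\sum_{A<u\le2A}\Big|\sum_{D<d\le2D}\Lambda(d)\Big(W(ud)-\frac h{ud}\Big)\Big|,
\]
with $\frac12\le A\le\frac12U$ and $1\le D\le\frac12V$. Put $K:=AD/h$. Since $|W(n)-h/n|\le1$, we have
\begin{equation}\label{trivial}
\Sigma_2(A,D)\ll AD\le h/Z\qquad(K\le1/Z).
\end{equation}
From now on we suppose that $K>1/Z$, and we set
\[
Q:=KZ^3,\qquad B:=KZ^4,\qquad L_r:=\lfloor B/r\rfloor\quad(1\le r\le Q).
\]
Thus $Q>Z^2$, $B>Z^3$ and $L_r\ge\lfloor Z\rfloor$. From \eqref{C1} and \eqref{C2} we get
\begin{equation}\label{C3}
QD^\sigma\le Z^{-3}\min(h,D),\qquad B\le D^\kappa\le D^{1/2},
\end{equation}
and then
\begin{equation}\label{C4}
\frac{xQB^2}{AD^3}=\frac{Z^9A^2V}{h^2}\le1,\qquad
\frac{hQB}{AD^2}=\frac{Z^3B}D\le1,\qquad BZ\le\frac D{KZ}.
\end{equation}
For $A<u\le2A$, we have $(x/u)Q/D^2\ge xZ^3/(2hD)\ge Z$. So Lemma \ref{slope} applies with $y=x/u$. It provides coprime integers $r=r(u,z)\le Q$ and $a=a(u,z)$ with
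\begin{equation}\label{approx}
\Big|a-\frac{rx}{uz^2}\Big|\le\frac1Q,\qquad
\int_D^{2D}\frac{Z\dd z}{r(u,z)}\ll\frac{D\log x}{KZ^2}\ll\frac D{KZ}.
\end{equation}

\subsection{Decomposition of a block into progressions}

\begin{lemma}\label{block}
Let $A<u\le2A$, $D\le z\le2D$ and $r=r(u,z)$. Then
\begin{equation}\label{block1}
\begin{split}
\frac1B\sum_{z<d\le z+B}\Lambda(d)W(ud)=\frac h{uz}
&+O\Big(\Big(\frac Zr+\frac1{KZ}\Big)\log x\Big)\\
&+O\Big(\frac1r\sum_{z<n\le z+r}W(un)\,|\Delta(n;r,L_r)|\Big)
\end{split}
\end{equation}
and
\begin{equation}\label{block2}
\frac1r\sum_{z<n\le z+r}W(un)\ll\frac1K+\frac Zr.
\end{equation}
\end{lemma}

\begin{proof}
Let $d$ be an integer in $(z,z+B]$. The quantity $W(ud)$ counts the integers $m$ with $x/(ud)<m\le(x+h)/(ud)$. Substituting $b=rm+ad$, we see that it counts the integers $b\equiv ad\pmod r$ with
\begin{equation}\label{range}
\frac{rx}{ud}+ad<b\le\frac{rx}{ud}+ad+\frac{rh}{ud}.
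\end{equation}
This range hardly depends on $d$. Indeed, put $\beta:=rx/(uz)+az$ and $\ell:=rh/(uz)$, so that $\ell\le r/K$. Then
\[
\frac{rx}{ud}+ad-\beta=\Big(a-\frac{rx}{uz^2}\Big)(d-z)+\frac{rx(d-z)^2}{uz^2d}.
\]
The first term on the right is at most $B/Q=Z$ in absolute value. By \eqref{C4}, the second is at most $1$, and $|rh/(ud)-\ell|\le1$. Define
\[
J^-:=(\beta+2Z,\beta+\ell-2Z]\cap\mathbb Z,\qquad J^+:=(\beta-2Z,\beta+\ell+2Z]\cap\mathbb Z,
\]
where $J^-$ may be empty. The set of integers in \eqref{range} contains $J^-$ and is contained in $J^+$. Hence, for every integer $d\in(z,z+B]$,
\begin{equation}\label{sandwich}
\#\{b\in J^-:b\equiv ad\ (\mathrm{mod}\ r)\}\le W(ud)\le\#\{b\in J^+:b\equiv ad\ (\mathrm{mod}\ r)\}.
\end{equation}
Since $(a,r)=1$ and $r\le B$, summing the upper bound over $z<d\le z+r$ gives $\#J^+\ll\ell+Z$. This proves \eqref{block2}.

Each $b$ determines one class of $d$ modulo $r$, and this class has $O(B/r)$ elements in $(z,z+B]$. As $\#(J^+\smallsetminus J^-)\ll Z$, we deduce from \eqref{sandwich} that
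\begin{equation}\label{classes}
\sum_{z<d\le z+B}\Lambda(d)W(ud)=\sum_{b\in J^-}\ \sum_{\substack{z<d\le z+B\\ad\equiv b\ (\mathrm{mod}\ r)}}\Lambda(d)+O\Big(\frac{ZB}r\log x\Big).
\end{equation}
Let $n_b$ be the integer in $(z,z+r]$ with $an_b\equiv b\pmod r$. Apart from at most two terms, the inner sum runs over $n_b+jr$ with $1\le j\le L_r$. Moreover $(n_b,r)=(b,r)$. The inner sum therefore equals
\[
\frac B{\phi(r)}\mathbf 1_{(b,r)=1}+L_r\Delta(n_b;r,L_r)+O(\log x).
\]

We sum these three terms over $b\in J^-$. By M\"obius inversion, the first gives
\[
\frac Br\Big(\max(\ell-4Z,0)+O\Big(\frac{r\tau(r)}{\phi(r)}\Big)\Big)=\frac{Bh}{uz}+O\Big(\frac{ZB}r\Big).
\]
For the second, the lower bound in \eqref{sandwich} shows that a given $n$ equals $n_b$ for at most $W(un)$ values $b\in J^-$. The third gives $O(\ell\log x)$, and $\ell\le Q/K=B/(KZ)$. Inserting these estimates into \eqref{classes} and dividing by $B$, we obtain \eqref{block1}.
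\end{proof}

\subsection{The case of a small prime variable: $d\le V$}

\begin{lemma}\label{small}
With the parameters \eqref{par}, we have $\Sigma_2\ll x^\eps hZ^{-1/k}$.
\end{lemma}

\begin{proof}
By \eqref{trivial}, it is enough to bound $\Sigma_2(A,D)$ for $K>1/Z$. We integrate \eqref{block1} over $D\le z\le2D$. On the left, each $d$ receives a weight in $[0,1]$. This weight equals $\mathbf 1_{(D,2D]}(d)$ unless $d$ lies in $(D,D+B]$ or $(2D,2D+B]$. For those $d$ we have $W(ud)\le1+1/K\ll Z$, so they contribute $O(BZ\log x)$.

The main term integrates to $(h/u)\log2$. By \eqref{quasi} and \eqref{C3},
\[
\sum_{D<d\le2D}\frac{\Lambda(d)}d=\log2+O(D^{\sigma-1+\eps})=\log2+O(x^\eps/Z).
\]
We now sum over $u$ and use \eqref{C4}, \eqref{approx} and $AD/K=h$. This gives
\begin{equation}\label{toR}
\Sigma_2(A,D)\ll\frac{x^\eps h}Z+R,\qquad R:=\sum_{r\le Q}\sum_{D<n\le3D}w(n,r)\,|\Delta(n;r,L_r)|,
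\end{equation}
where
\[
w(n,r):=\sum_{A<u\le2A}\frac{W(un)}r\,\operatorname{meas}\big\{z\in[D,2D]\cap[n-r,n):r(u,z)=r\big\}.
\]

We need two bounds for these weights. By \eqref{block2} and \eqref{approx}, their total mass is
\[
\sum_{r,n}w(n,r)\ll\sum_{A<u\le2A}\int_D^{2D}\Big(\frac1K+\frac Z{r(u,z)}\Big)\dd z\ll\frac{AD}K=h.
\]
The divisor bound shows that this mass is well spread:
\[
w(n,r)\le\sum_{u\ge1}W(un)=\sum_{x/n<m\le(x+h)/n}\tau(m)\ll x^\eps\Big(1+\frac hD\Big).
\]

Since $rL_r\le B\le D^\kappa$, Lemma \ref{moments} applies. As $L_r^{k/2}\gg Z^{k/2}\ge x$, it gives $\cM_k(3D;r,L_r)\ll x^\eps D^\sigma$. By H\"older's inequality and \eqref{C3},
\[
R^k\ll x^\eps h^{k-1}\Big(1+\frac hD\Big)\sum_{r\le Q}\cM_k(3D;r,L_r)
\ll x^\eps h^k\Big(\frac1h+\frac1D\Big)QD^\sigma\ll\frac{x^\eps h^k}{Z^3}.
\]
With \eqref{toR}, this proves the lemma.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}

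Let $U\le M\le x/V=h/Z^2$, and put $N:=2x/M$ and $L:=\lfloor Z\rfloor$. Then $ML\le h/Z$. Also $L\le N^\kappa$, because $N\ge\sqrt x$. Lemma \ref{moments} and \eqref{par} give
\[
\cM_k(N;1,L)\ll x^\eps(x/U)^\sigma=x^\eps h/Z.
\]
By Lemma \ref{large}, summed over dyadic values of $M$, we have $\Sigma_1\ll x^\eps hZ^{-1/k}$. Lemma \ref{small} gives the same bound for $\Sigma_2$. By \eqref{quasi}, Lemma \ref{decomp} applies, and its other terms are $O(x^\eps h/Z)$ by \eqref{C2} and $V\ge\sqrt x$. Hence
\[
\psi(x+h)-\psi(x)-h\ll hx^{-\eta/k+\eps},
\]
and \eqref{pnt} holds with $\delta=\eta/(2k)$. \qed

\medskip
For $h\le x$, the interval $(x,x+h]$ contains $O((1+h/\sqrt x)\log x)$ higher prime powers. They may therefore be discarded from \eqref{pnt}, after decreasing $\delta$ if necessary. Corollary \ref{cor} follows on taking first $h=x^\theta$, and then $x=n^2$, $h=2n+1$.

\section{Proof of Theorem \ref{fourth}}

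Hypothesis \eqref{hyp4} says that
\begin{equation}\label{four}
\cM_4(X;1,L)\ll X^{1+\eps}L^{-2}\qquad(L\le X^{1/4}).
\end{equation}
With $L=\lfloor X^{1/4}\rfloor$, H\"older's inequality gives
\[
\psi(X)-X=\sum_{n\le X}\Delta(n;1,L)+O(L\log X)\ll X^{7/8+\eps},
\]
so Lemma \ref{decomp} is available. Let $26/53<\theta<\frac12$ and assume \eqref{size}. For a small $\eta>0$, put
\[
Z:=x^\eta,\qquad U:=xZ^2/h^2,\qquad V:=x^2Z^3/h^3.
\]
Then \eqref{UV} holds, and $U+hUV/x+hV^{-1/10}\ll h/Z$.

For $U\le M\le x/V$, put $N:=2x/M$ and
\[
L:=\big\lfloor\min\big(N^{1/4},\,h/(ZM)\big)\big\rfloor.
\]
We have $L\ge1$, since $h/(ZM)\ge xZ^2/h^2$. Moreover
\[
\frac N{L^2}\ll\Big(\frac xU\Big)^{1/2}+\frac{Z^2xM}{h^2}\ll\frac hZ.
\]
By \eqref{four} and Lemma \ref{large}, it follows that $\Sigma_1\ll x^\eps hZ^{-1/4}$.

The hypothesis gives no information on progressions, so we bound $\Sigma_2$ unconditionally. We have
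\[
W(ud)-\frac h{ud}=s\Big(\frac x{ud}\Big)-s\Big(\frac{x+h}{ud}\Big).
\]
Since $\theta>6/13$, we have $V\le(x/U)^{2/3}$ for small $\eta$. Split the sum over $d$ into dyadic ranges, and let $y$ be $x/u$ or $(x+h)/u$. We use Lemma \ref{lwy} when $D\ge y^{6/13}$, and the trivial bound $O(D)$ otherwise. Summing over $u\le U$ gives
\[
\Sigma_2\ll x^\eps\big(x^{6/13}U^{7/13}+x^{1/6}U^{5/6}V^{7/12}\big)
\ll Z^4\big(x^{1-14\theta/13}+x^{(26-41\theta)/12}\big).
\]
The last two exponents are smaller than $\theta$ when $\theta>13/27$ and $\theta>26/53$ respectively. Thus $\Sigma_2\ll h/Z$ if $\eta$ is small enough, and Lemma \ref{decomp} completes the proof. \qed

\section{Proof of Theorem \ref{prog}}

We may suppose that $\frac12<\vartheta<32/63$. Let $q\le x^\vartheta$ and $(a,q)=1$, and put
\[
h:=x/q\ge x^{1-\vartheta},\qquad Z:=x^\eta,\qquad U:=x^{2\vartheta-1}Z^2,\qquad V:=x^\vartheta Z^2.
\]
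Since $\vartheta<32/63<8/15$, we can choose $\eta\in(0,\frac1{20}]$ so that
\begin{equation}\label{Cq}
Z^2UV^{15/16}\le x^{1-\vartheta},\qquad V^{3/4}\le\frac x{ZUV}.
\end{equation}
Fix an even $k\ge2/\eta$. The hypothesis gives $\psi(t)=t+O(t^{1/2+\eps})$. It is therefore enough to prove that
\begin{equation}\label{goal}
\sum_{n\le x}\Lambda(n)f(n)\ll x^\eps hZ^{-1/k},\qquad
f(n):=\mathbf 1_{n\equiv a\ (\mathrm{mod}\ q)}-\frac{\mathbf 1_{(n,q)=1}}{\phi(q)}.
\end{equation}

The terms $n\le V$ contribute $O(x^\eps V/q)$, which is acceptable. By \eqref{vaughan}, the others contribute $T_1-T_2-T_3$, where
\begin{align*}
T_1&:=\sum_{u\le U}\mu(u)\sum_{m\le x/u}f(um)\log m,\\
T_2&:=\sum_{u\le U}\mu(u)\sum_{d\le V}\Lambda(d)\sum_{m\le x/(ud)}f(udm),\\
T_3&:=\sum_{U<m\le x/V}c(m)\sum_{V<d\le x/m}\Lambda(d)f(md).
\end{align*}
Only variables coprime to $q$ contribute. For $(u,q)=1$, the function $m\mapsto f(um)$ has sum $0$ over a period, and its absolute value has sum at most $2$. Partial summation gives $T_1\ll U\log x\ll h/Z$.

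\medskip
We treat $T_3$ by the first counting method. Let $L:=\lfloor Z\rfloor$. For $(m,q)=1$, let $\mathcal N_m$ be the set of integers $n\in(V,x/m]$ with $mn\equiv a\pmod q$. It is a progression of difference $q$ with $(x/m-V)/q+O(1)$ terms, all coprime to $q$. Translating it by $jq$ and averaging over $j\le L$, we get
\[
\sum_{n\in\mathcal N_m}\Lambda(n)=\frac{x/m-V}{\phi(q)}+\sum_{n\in\mathcal N_m}\Delta(n;q,L)+O(L\log x).
\]
Together with the estimate for $\psi$, this shows that
\[
\sum_{V<d\le x/m}\Lambda(d)f(md)=\sum_{n\in\mathcal N_m}\Delta(n;q,L)+O\Big(x^\eps\Big(L+\frac{(x/m)^{1/2}}q\Big)\Big).
\]
The error terms contribute $\ll x^\eps(xL/V+hV^{-1/2})\ll x^\eps h/Z$ to $T_3$.

Now restrict $m$ to $(M,2M]$, where $U\le M\le x/V$, and put $N:=x/M\ge V\ge q$. There are $O(h)$ pairs $(m,n)$ with $n\in\mathcal N_m$, and each $n\le N$ occurs at most $1+M/q$ times. Since $qL\le V/Z\le N^{1-\eta}$, Lemma \ref{moments} with $\kappa=1-\eta$ gives $\cM_k(N;q,L)\ll x^\eps N^{1/2}$. By H\"older's inequality,
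\[
\Big(\frac1h\sum_m\sum_{n\in\mathcal N_m}|\Delta(n;q,L)|\Big)^k
\ll\frac{x^\eps N^{1/2}}h\Big(1+\frac Mq\Big)
=x^\eps\Big(\frac{N^{1/2}}h+N^{-1/2}\Big)\ll\frac{x^\eps}Z,
\]
because $N^{1/2}\le(x/U)^{1/2}\le h/Z$. Summing over dyadic $M$ gives $T_3\ll x^\eps hZ^{-1/k}$.

\medskip
It remains to bound $T_2$. For $(ud,q)=1$, counting the integers $m\equiv a\overline{ud}\pmod q$ and the integers $m$ coprime to $q$ gives
\[
\sum_{m\le x/(ud)}f(udm)=s\Big(-\frac{a\overline{ud}}q\Big)-s\Big(\frac h{ud}-\frac{a\overline{ud}}q\Big)+O\Big(\frac{\tau(q)}{\phi(q)}\Big).
\]
The error terms contribute $\ll x^\eps UV/q\le x^\eps h/Z$. Fix $u\le U$ coprime to $q$, a number $\xi\in\{0,h/u\}$ and a dyadic range $(D,2D]$ with $2D\le V$. Put
\[
t_d:=\frac\xi d-\frac{a\overline{ud}}q,\qquad H:=\frac{ZuD}h,
\]
and let $\sum'$ denote summation over the $d\in(D,2D]$ coprime to $q$. Since $\Lambda\ge0$, Vaaler's approximation to $s$ \cite[Theorem A.6]{GK} gives
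\begin{equation}\label{vaaler}
{\sum}'\Lambda(d)s(t_d)\ll\frac DH+\sum_{1\le j\le H}\frac1j\Big|{\sum}'\Lambda(d)\e(jt_d)\Big|.
\end{equation}
This is trivially true also when $H<1$.

Let $1\le j\le H$. The factor $\e(j\xi/d)$ has total variation $O(Z)$ on $(D,2D]$, so partial summation removes it at the cost of a factor $O(Z)$. The remaining phase has the form $a'\overline d/q'$, where $q':=q/(j,q)$ and $(a',q')=1$. By \eqref{Cq},
\[
q'\ge\frac qH\ge\frac x{ZUV}\ge V^{3/4}.
\]
Replacing the condition $(d,q)=1$ by $(d,q')=1$ changes a partial sum by $O((\log x)^2)$. Lemma \ref{kloost} therefore applies, and since $q'\le V$ it gives
\[
{\sum}'\Lambda(d)\e(jt_d)\ll x^\eps ZV^{15/16}.
\]
We insert this into \eqref{vaaler}, note that $D/H=h/(uZ)$, and sum over $u$ and $D$. By \eqref{Cq},
\[
T_2\ll x^\eps\Big(\frac hZ+ZUV^{15/16}\Big)\ll\frac{x^\eps h}Z.
\]
This proves \eqref{goal}, and with it the asymptotic formula.

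Finally, the class of $a$ contains $O(x^\eps(1+\sqrt x/q))$ squares up to $x$, and there are $O(x^{1/3})$ higher prime powers in all. Their contribution is negligible compared with $x/q$. The class thus contains a prime $p\le x$ whenever $x$ is large and $x\ge q^{1/\vartheta}$. \qed

\end{document}
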